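\documentclass[11pt]{amsart}

\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Refined Ruan Invariants and Symplectic Knot Surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We split Ruan's count of embedded pseudoholomorphic tori according to a higher spin structure which each torus inherits from the canonical bundle.  The resulting numbers are deformation invariants of certain simply connected symplectic 4-manifolds, and they are not determined by the Seiberg-Witten invariants.  For the Fintushel-Stern manifolds $E(n)_K$, with $K$ a fibered knot, we express them through the fixed points of the monodromy.  It follows that for every $n\ge 1$ there are infinitely many fibered knots with the same Alexander polynomial whose manifolds $E(n)_K$ are pairwise not symplectically deformation equivalent.  In particular, infinitely many deformation classes of symplectic homotopy K3 surfaces share one first Chern class and one Seiberg-Witten invariant.
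\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Counts of pseudoholomorphic curves, which go back to Gromov \cite{Gr}, are the principal invariants of a symplectic structure up to deformation.  In dimension four, Ruan \cite{R} and Taubes \cite{T1} showed how to count embedded curves, and Taubes \cite{T2} identified the result with the Seiberg-Witten invariants.  This identification is also a limitation: the counts cannot separate two symplectic manifolds which have the same first Chern class and the same Seiberg-Witten invariants.  The standard examples of inequivalent symplectic forms on a simply connected 4-manifold (\cite{MT}, \cite{Sm}, \cite{Vi}) are all detected by their first Chern classes.

The knot surgery manifolds of Fintushel and Stern \cite{FS1} are the classical test of this limitation.  To a knot $K\subset S^3$ they attach a manifold $E(n)_K$ homeomorphic to the elliptic surface $E(n)$.  It is symplectic when $K$ is fibered, and its Seiberg-Witten invariants record the Alexander polynomial $\Delta_K$ and nothing else.  Fintushel and Stern conjectured that $E(2)_K$ remembers the knot itself; mirror images have to be allowed, see \cite{Ak}.  Manifolds with equal Seiberg-Witten invariants have been distinguished in the presence of a fundamental group, by passing to covers (\cite{FS2}, and \cite{PY} for infinite families).  In the simply connected case a question of the same kind arises for pairs of Horikawa surfaces, see \cite{Au} and the recent preprint \cite{AK}.  For the manifolds $E(n)_K$, it has to our knowledge remained open whether even the symplectic deformation class depends on more than $\Delta_K$.

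In this paper we show that it does.  For every $n\ge 1$ we construct fibered knots with one and the same Alexander polynomial for which the manifolds $E(n)_K$ fall into infinitely many deformation classes, see Theorem \ref{main}.  Thus the homeomorphism type, the first Chern class, the symplectic class and the Seiberg-Witten invariants of a simply connected symplectic 4-manifold do not determine it up to deformation, not even up to finitely many possibilities.  We do not decide whether our examples are diffeomorphic, so the smooth conjecture of Fintushel and Stern is not settled here.

The method shares some features with the relative invariants of Dorfmeister and Li \cite{DL}.  They count embedded submanifolds, with an almost complex structure which is prescribed along a hypersurface and generic away from it, and they refine the count by rim tori.  In general, any discrete datum carried by an embedded curve will split the count, provided it is constant in families.  We use a datum that needs no auxiliary hypersurface.  If the canonical class is $kF$, then every symplectic torus in the class $F$ carries a $(k+1)$-st root of its own canonical bundle, and we sort the tori by the order of this root.  Such roots are familiar from the monodromy of linear systems \cite{Sa}, and for canonical curves from \cite{LP}.  The correspondence between tori and periodic orbits that we use is that of Ionel and Parker \cite{IP}.

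Section \ref{setup} defines the order of a torus, recalls knot surgery and states the main result.  In Section \ref{invariant} we define the refined Ruan invariants and prove their invariance.  Section \ref{structure} determines the tori in $E(n)_K$ for an almost complex structure which is prescribed on the knot complement and generic elsewhere.  The tori in the knot complement correspond to fixed points of the monodromy, and their orders are read off from self-linking numbers.  In Section \ref{number} we turn this into a formula in the Fox calculus, with coefficients in a Heisenberg group.  Section \ref{calc} evaluates the formula on an explicit family of knots.

\section{\label{setup}Symplectic Tori and Knot Surgery Manifolds}

This section describes the tori to be counted, the label attached to each of them, and the manifolds in which we will count them.  We identify homology and cohomology by Poincar\'e duality.  Two symplectic manifolds $(X,\omega)$ and $(X',\omega')$ are {\it deformation equivalent} if there is a diffeomorphism $f:X\to X'$ such that $f^*\omega'$ and $\omega$ are joined by a path of symplectic forms.

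Throughout, $(X,\omega)$ is a closed, simply connected symplectic 4-manifold with
\begin{equation}\label{toroidal}
c_1(\omega)=-kF,\qquad k\ge 1,\qquad F\in H_2(X,\Z)\mbox{ primitive},\qquad F^2=0.
\end{equation}
Both $k$ and $F$ are determined by $c_1(\omega)$.  We put $r=k+1$.

\subsection{\label{order}The Order of a Symplectic Torus}

Let $T\subset X$ be an embedded symplectic torus in the class $F$.  Choose an $\omega$-tame almost complex structure for which $T$ is pseudoholomorphic.  Let $\mathcal K$ be the canonical bundle of $X$, $N$ the normal bundle of $T$, and $L$ a complex line bundle with $c_1(L)=F$.  Choose an isomorphism $\mathcal K\cong L^k$.  Choose also a section of $L$ which vanishes exactly along $T$ and whose derivative is a complex linear isomorphism $N\to L|_T$.  These choices give
\begin{equation}\label{adj}
T^*T\cong \mathcal K|_T\otimes N\cong L^r|_T .
\end{equation}
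The bundle $L|_T$ has degree $0$.  The $r$-th power of a trivialization of $L|_T$ is a trivialization of $T^*T$.  On the other hand, $T^*T$ has a canonical homotopy class of trivializations, the translation invariant one for any identification $T\cong\mathbb R^2/\Z^2$.  The difference of the two is a class in $H^1(T,\Z)$.

\begin{definition}
The reduction of this class modulo $r$ is denoted by $\rho(T)\in H^1(T,\Z/r)$.  The {\it order} of $T$ is the order of $\rho(T)$ in this group.
\end{definition}

\begin{lemma}\label{rho}
The class $\rho(T)$ does not depend on the choices made.  It is locally constant in any family $(\omega_t,T_t)$ of symplectic forms and symplectic tori.
\end{lemma}

\begin{proof}
The space of admissible choices of almost complex structure is connected.  Two isomorphisms $\mathcal K\cong L^k$ differ by a map $X\to \C^*$.  So do two sections, since their quotient extends continuously and without zeros across $T$.  Such a map is null-homotopic because $H^1(X,\Z)=0$.  Changing the trivialization of $L|_T$ changes the difference class by an element of $rH^1(T,\Z)$.  Finally, all choices can be made continuously in a family.
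\end{proof}

The same argument shows that if $T$ lies in the interior of a simply connected codimension $0$ submanifold of $X$, then all choices may be made on this submanifold alone.

\subsection{Non-Degenerate Tori}

For an $\omega$-tame $J$, let $\mathcal M(J)$ be the set of embedded connected $J$-holomorphic tori in the class $F$.  Each $T\in\mathcal M(J)$ has a normal deformation operator $D_T$, a real linear Cauchy-Riemann operator of index $0$ on $N$.  The torus is {\it non-degenerate} if $D_T$ is invertible.  In that case its sign is $\varepsilon(T)=(-1)^\nu$, where $\nu$ is the spectral flow modulo $2$ from $D_T$ to an invertible complex linear operator, see \cite{T1} or Section 5 of \cite{DL}.

\begin{definition}
An $\omega$-tame $J$ is {\it admissible} if every $J$-holomorphic stable map of arithmetic genus one in the class $F$ is an isomorphism onto a non-degenerate element of $\mathcal M(J)$.
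\end{definition}

\subsection{\label{surgery}Knot Surgery}

Fix $n\ge 1$.  Give the elliptic surface $E(n)$ a symplectic form for which the smooth fibers are symplectic of area $1$, and for which the form and the fibration are products on a neighborhood $T^2\times D^2$ of one fiber.  Let $W$ be the complement of a smaller product neighborhood of this fiber.  We use three standard facts: $W$ is simply connected, the vanishing cycles in $W$ generate the first homology of a fiber, and the monodromy group of the fibration on $W$ is $SL_2(\Z)$.

Let $K\subset S^3$ be a fibered knot of genus $g\ge 1$ with fiber surface $\Sigma$.  Represent its monodromy by an area preserving diffeomorphism $\varphi$ of $\Sigma$ which is the identity near $\partial\Sigma$.  The knot exterior is
\[
Y=\Sigma\times[0,1]\big/(p,1)\sim(\varphi(p),0).
\]
Let $s$ be the coordinate on $[0,1]$, and let $\omega_\varphi$ be the closed 2-form on $Y$ induced by the area form.  On $Z=S^1\times Y$, with coordinate $t\in\mathbb R/\Z$ on the first factor, consider the symplectic form $\omega_\varphi+dt\wedge ds$.  Near its boundary, $Z$ is the product of $T^2$ with a collar of $\partial\Sigma$.  Hence it can be glued to $W$ in place of the removed neighborhood.  The result
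\[
E(n)_K=W\cup Z
\]
is the symplectic knot surgery manifold of \cite{FS1}, an instance of the symplectic sum \cite{Go}.  An isotopy of $\varphi$ through maps of the same kind changes the symplectic form by a deformation.

The manifold $E(n)_K$ is simply connected.  Its second homology is generated by the image of $H_2(W)$ and by a section of $W$ capped off with $\Sigma$.  The fiber class $F$ meets this surface once, so it is primitive, and $c_1=-(n-2+2g)F$.  Thus (\ref{toroidal}) holds, with
\begin{equation}\label{r}
r=n-1+2g .
\end{equation}

For two knots, these generators identify the intersection forms, and by \cite{Fr} the identification is induced by a homeomorphism.  It preserves $F$.  It preserves $c_1$ if the genera agree, and it preserves the symplectic class if the fiber surfaces have equal areas.  By \cite{FS1}, it preserves the Seiberg-Witten invariants if the Alexander polynomials agree; for $n=1$ this refers to the invariants in both chambers.

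\subsection{Main Result}

The remaining sections prove the following theorem.  The integer $Ru_1$ is the signed number of tori of order $1$, see Definition \ref{defRu}.

\begin{theorem}\label{main}
There are fibered knots $K_j\subset S^3$, $j\ge 0$, of genus $3$ and with Alexander polynomial $(t^2-t+1)^3$, which have the following property.  Let $n\ge 1$, let $K'$ be any fibered knot or the unknot, and put $X_j=E(n)_{K_j\#K'}$, using fiber surfaces of equal area.  Then:
\begin{enumerate}
\item Any two of the simply connected symplectic manifolds $X_j$ are related by a homeomorphism which preserves the first Chern class, the symplectic class and the Seiberg-Witten invariants.
\item $Ru_1(X_j)\to-\infty$ as $j\to\infty$.  In particular, each deformation class contains only finitely many of the $X_j$.
\end{enumerate}
\end{theorem}

For $n=2$ the manifolds $X_j$ are homeomorphic to the K3 surface.

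\section{\label{invariant}The Refined Ruan Invariant}

In this section we count the tori of a given order.  Since the class $F$ is primitive, multiple covers do not occur, and the analysis is that of Ruan's invariant.

\subsection{Compactness}

\begin{lemma}\label{compact}
Consider a $J$-holomorphic stable map of arithmetic genus one in the class $F$.  Assume that the simple curves underlying its non-constant components have non-negative index.  Then it is an isomorphism onto an element of $\mathcal M(J)$.
\end{lemma}

\begin{proof}
A simple curve of genus $g'$ in the class $A$ has index $2(c_1(A)+g'-1)$.  So the underlying spheres have $c_1\ge 1$, and an underlying curve of genus one has $c_1\ge 0$.  As $c_1(F)=-kF^2=0$, there are no underlying spheres.  Hence there is exactly one non-constant component, and it covers a simple curve of genus one.  By stability there are no constant components.  The degree of the cover is $1$ because $F$ is primitive.  The adjunction formula, with $F^2=c_1(F)=0$, shows that the curve is embedded.
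\end{proof}

\subsection{The Number $Ru_\ell(X,\omega)$}

For generic $J$ all simple curves are regular \cite{McS}, so $J$ is admissible by Lemma \ref{compact}.  For any admissible $J$ the set $\mathcal M(J)$ is discrete and, by Gromov compactness, finite.

\begin{definition}\label{defRu}
Let $\ell$ be a divisor of $r$ and let $J$ be admissible.  The {\it refined Ruan invariant} is
\[
Ru_\ell(X,\omega)=\sum_{T\in\mathcal M(J)\ \mathrm{of\ order}\ \ell}\varepsilon(T).
\]
\end{definition}

The sum of these numbers over all $\ell$ is Ruan's invariant of the class $F$.

\subsection{Invariant Properties of $Ru_\ell(X,\omega)$}

\begin{theorem}\label{inv}
The number $Ru_\ell(X,\omega)$ does not depend on the admissible $J$.  It takes the same value on deformation equivalent manifolds.
\end{theorem}

\begin{proof}
Let $J$ be admissible and let $J_i\to J$.  A sequence of $J_i$-holomorphic stable maps of genus one in the class $F$ has a subsequence converging to an embedded non-degenerate torus, and the convergence is then smooth.  By the implicit function theorem, every $J'$ close to $J$ is therefore admissible, and $\mathcal M(J')$ is obtained from $\mathcal M(J)$ by small isotopies which preserve signs.  They preserve orders by Lemma \ref{rho}.  So it suffices to compare generic almost complex structures.

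Let $\omega_t$ be a path of symplectic forms.  The data $k$ and $F$ are constant along it.  Join generic $J_0$ and $J_1$ by a generic path $J_t$ of $\omega_t$-tame structures.  Every simple $J_t$-holomorphic curve has index at least $-1$, hence at least $0$, since indices are even.  By Lemma \ref{compact} and Gromov compactness, the set of pairs $(t,T)$ with $T\in\mathcal M(J_t)$ is a compact 1-manifold.  It is oriented, and its boundary is $\mathcal M(J_1)-\mathcal M(J_0)$ with the signs $\varepsilon$ (\cite{R}, \cite{T1}).  By Lemma \ref{rho} the order is constant on each of its components.  The components of order $\ell$ give the required cobordism.

Finally, all definitions are natural under diffeomorphisms.
\end{proof}

\section{\label{structure}The Structure of $\mathcal M(J)$ for Knot Surgery Manifolds}

Let $X=E(n)_K$.  We construct an admissible $J$ for which every torus either lies in a part of $X$ that does not depend on $K$, or is explicitly known.  We then find the signs and the orders of the explicit tori.

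\subsection{Adapted Almost Complex Structures}

Use coordinates $(u,\theta)\in[0,3]\times\mathbb R/\Z$ on a collar of $\partial\Sigma=\{u=0\}$, in which the area form is constant.  Choose the representative $\varphi$ so that on this collar
\[
\varphi(u,\theta)=(u,\theta+\psi(u)),
\]
where $\psi=0$ for $u\le 1$, $0<\psi<1$ for $u>1$, and $\psi$ is an irrational constant for $u\ge 3/2$.  The collar and the function $\psi$ are taken to be the same for all knots.  After a small Hamiltonian perturbation outside the collar, all fixed points of $\varphi$ outside the collar are non-degenerate.  Denote this finite set of fixed points by $\mathrm{Fix}$.  Each $x\in\mathrm{Fix}$ gives a closed orbit $\gamma_x=\{x\}\times[0,1]\subset Y$ and a torus $T_x=S^1\times\gamma_x$ in the class $F$.

Let $W'$ be the union of $W$ with the part of $Z$ over $\{u\le 2\}$, and let $Z'=X\setminus W'$.  The symplectic manifold $W'$ is simply connected and does not depend on $K$.

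On $Z$ we have the splitting $TX=\xi\oplus\langle\partial_t,\partial_s\rangle$, where $\xi$ is tangent to the copies of $\Sigma$.  We call the second summand horizontal.  A tame $J$ is {\it adapted} if on the closure of $Z'$ it is independent of $t$, preserves $\xi$ and sends $\partial_t$ to $\partial_s$.  Over $\{2\le u\le 3\}$ we use one fixed such structure for all knots.

\begin{lemma}\label{confine}
Let $J$ be adapted.  A $J$-holomorphic stable map in the class $F$ either has its image in $W'$, or has a single non-constant component, which is an isomorphism onto some $T_x$.
\end{lemma}

\begin{proof}
Let $\chi\ge 0$ be a smooth function on $\Sigma$ which depends only on $u$ in the collar, vanishes exactly on $\{u\le 2\}$, and equals $1$ near $u=3$ and outside the collar.  It is invariant under $\varphi$.  Hence $\Omega=\chi\,\omega_\varphi$ is a closed form on $Z$, which we extend by zero to $X$.  We have $\Omega(v,Jv)\ge 0$ everywhere, and on $Z'$ equality holds only for horizontal $v$.  Moreover $\Omega(F)=0$, as $F$ is represented in $W$.

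So $\Omega$ integrates to zero over each component of the stable map, and a non-constant component is horizontal wherever it meets $Z'$.  The function $\chi$ is constant on horizontal leaves.  Therefore a component which meets $Z'$ stays in $Z'$ and covers a compact leaf.  Such a leaf is the product of $S^1$ with a closed orbit of $\varphi$, and its area is the period of the orbit.  Since the total area is $\omega(F)=1$, the period and the degree are both $1$, and there is no other non-constant component.
\end{proof}

The next lemma is the transversality argument of Section 3.2 of \cite{DL}: a curve which leaves the region where $J$ is prescribed can be made regular by perturbations away from that region.

\begin{lemma}\label{outside}
The restriction of an adapted $J$ to $W'$ can be chosen, independently of $K$, so that every stable map of arithmetic genus one in the class $F$ with image in $W'$ is an isomorphism onto a non-degenerate torus.  The signed number of these tori of order $\ell$ is an integer $c_\ell(n,g)$ which does not otherwise depend on $K$.
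\end{lemma}

\begin{proof}
A $J$-holomorphic curve contained in the hypersurface $\partial W'$ would be horizontal.  There is no such closed curve, because $\psi(2)$ is irrational.  So every simple curve in $W'$ has an injective point in the interior of $W'$.  By the standard argument \cite{McS}, all these curves are regular for a generic perturbation of $J$ in the interior.  The first statement follows from Lemma \ref{compact}.

By the Mayer-Vietoris sequence, the kernel of $H_2(W')\to H_2(X)$ is generated by the two tori in $\partial Z$ which contain the curve $\partial\Sigma$.  Hence the set of tori in $W'$ which represent $F$ does not depend on $K$, and neither do their signs.  The bundle $L$ is trivial on $W'$.  By the remark after Lemma \ref{rho}, the orders of the tori depend only on $W'$ and on $r=n-1+2g$.
\end{proof}

\subsection{Signs}

Let $\ind(x)=\operatorname{sign}\det(1-d\varphi_x)$ be the fixed point index.  The following computation is known, see \cite{IP}.

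\begin{lemma}\label{sign}
For adapted $J$, the torus $T_x$ is non-degenerate and $\varepsilon(T_x)=\ind(x)$.
\end{lemma}

\begin{proof}
In a unitary trivialization of $\xi$ along $\gamma_x$, the deformation operator is $\partial_t+A$.  Here $A=i\partial_s+S(s)$, with $S(s)$ a real symmetric $2\times2$ matrix, and the return map $\Phi$ of the equation $A\eta=0$ is $d\varphi_x$.  The operator $A$ is self-adjoint.  Expanding in Fourier series in $t$, we see that for any $S$ the kernel of $\partial_t+A$ is $\ker A\cong\ker(1-\Phi)$.  This proves non-degeneracy.

Deform $S$ generically to a constant multiple of the identity, the multiple not lying in $2\pi\Z$.  The final operator is complex linear and invertible.  Its return map is a non-trivial rotation, so $\det(1-\Phi)>0$ at the end of the path.  Along the path a one-dimensional kernel appears exactly when $\det(1-\Phi)$ changes sign.  Hence the spectral flow is even if and only if $\ind(x)=1$.
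\end{proof}

\subsection{Orders}

Fix a base point $*\in\Sigma$ with $0<u<1$.  Its orbit $m\subset Y$ is a meridian of $K$.  We have $H^2(Y,\Z)=0$, and the restriction $H^1(Y,\Z)\to H^1(m,\Z)$ is an isomorphism.  So up to homotopy there is a unique trivialization $\tau$ of $\xi$ over $Y$ which restricts to $\partial_u$ along $m$.

For a section $\gamma$ of the fibration $Y\to S^1$, lying in the interior of $Y$, let $\gamma^\tau$ be its push-off along $\tau$.  Define the self-linking number in $S^3$ by
\[
\sigma(\gamma)=\lk(\gamma,\gamma^\tau).
\]
It is invariant under homotopies of sections, as these are isotopies of framed knots.  Note that $\sigma(m)=0$.

\begin{lemma}\label{selflink}
The order of $T_x$ is the order of $\sigma(\gamma_x)$ in $\Z/r$.
\end{lemma}

\begin{proof}
Let $T=S^1\times\gamma$, where $\gamma$ is either $\gamma_x$ or $m$.  Its normal bundle is $\xi|_T$.  Choose a section $\zeta_\infty$ of $L$ vanishing exactly on a smooth fiber $F_\infty$ in the interior of $W$.  Over $Z$ it trivializes $L$, and hence $\mathcal K\cong L^k$.  The horizontal bundle is trivialized by $\partial_t$, so $\mathcal K|_Z\cong\xi^*$.  We obtain a trivialization $\tau'$ of $\xi$ over $Z$, which does not depend on $\gamma$.

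Let $\zeta$ be the section of $L$ used to define $\rho(T)$.  Its derivative, together with $\zeta_\infty$, gives a framing $\nu$ of $\xi|_T$.  Since $\partial_t$ is the translation invariant framing of $T$, equation (\ref{adj}) shows that
\begin{equation}\label{diff}
\rho(T)=\pm(\nu-\tau'|_T)\mod r .
\end{equation}

To identify $\nu$, consider the class $\kappa\in H^1(X\setminus(T\cup F_\infty),\Z)$ of the function $\zeta/\zeta_\infty$.  It takes the value $1$ on a meridian of $T$, and it vanishes on the push-off of $T$ along $\nu$.  It also vanishes on a fiber in $\partial W$, whose first homology is killed by vanishing cycles in $W\setminus F_\infty$.  The group $H_1(Z\setminus T)$ is generated by the first homology of this fiber and the meridian of $T$.  It follows that on $Z\setminus T$ the class $\kappa$ is pulled back from the class $\lk(\,\cdot\,,\gamma)$ on $Y\setminus\gamma$.  Hence $\nu$ is the pull-back of the Seifert framing of $\gamma$.

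Now take $\gamma=m$.  Then $\nu=\tau|_T$, and $T$ is isotopic through symplectic tori to a smooth fiber in $W$.  By Lemma \ref{rho}, the class $\rho$ of a smooth fiber is invariant under the monodromy group $SL_2(\Z)$, so it is zero.  By (\ref{diff}), the class $\tau'-\tau\in H^1(Z,\Z)$ is divisible by $r$ on $S^1\times m$.  Restriction to this torus is an isomorphism on $H^1$, so $\tau'-\tau$ is divisible by $r$ on $Z$.

We may therefore replace $\tau'$ by $\tau$ in (\ref{diff}).  For $\gamma=\gamma_x$ this gives $\rho(T_x)=\pm\sigma(\gamma_x)[ds]$, and $[ds]$ is primitive in $H^1(T_x,\Z)$.
\end{proof}

\section{\label{number}The Number $Ru_\ell(E(n)_K)$}

We now express the self-linking numbers, and with them the refined invariants, through the action of $\varphi$ on the free group $\pi=\pi_1(\Sigma,*)$.  Write $\langle v,w\rangle$ for the intersection number of the homology classes of $v,w\in\pi$, and put $[v,w]=vwv^{-1}w^{-1}$.

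\subsection{The Heisenberg Group}

Two elements of $\pi$ are {\it twisted conjugate}, $w\sim w'$, if $w'=\varphi(z)wz^{-1}$ for some $z\in\pi$.  Let $\mathcal H$ be the Heisenberg quotient of $\pi$.  It is the central extension of $H_1(\Sigma,\Z)$ by an infinite cyclic group with generator $\mathbf z$ in which
\[
[v,w]=\mathbf z^{\langle v,w\rangle}.
\]
The map $\varphi$ acts on $\mathcal H$ and fixes $\mathbf z$, so twisted conjugacy makes sense in $\mathcal H$.  For the use of this group in the study of mapping classes, see \cite{BPS}.

\begin{lemma}
For every $w\in\pi$ there is a unique integer $\lambda(w)$ such that $w\sim\mathbf z^{\lambda(w)}$ in $\mathcal H$.
\end{lemma}

\begin{proof}
Since $\Delta_K(1)=\pm1$, the map $\varphi_*-1$ is invertible on $H_1(\Sigma,\Z)$.  So $\varphi(z)wz^{-1}$ is null-homologous for a suitable $z$, and it is then a power of $\mathbf z$ in $\mathcal H$.  This $z$ is unique up to the center of $\mathcal H$, which acts trivially by twisted conjugation.
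\end{proof}

Clearly $\lambda(\mathbf zw)=\lambda(w)+1$.  For $x\in\mathrm{Fix}$ choose a path $\eta$ from $*$ to $x$, and put $w_x=\varphi(\eta)\eta^{-1}\in\pi$.  Its twisted conjugacy class does not depend on $\eta$.

\begin{lemma}\label{twolambda}
$\sigma(\gamma_x)=\pm2\lambda(w_x)$.
\end{lemma}

\begin{proof}
A section of $Y\to S^1$ is a path $p$ in $\Sigma$ with $p(0)=\varphi(p(1))$.  In particular, a loop $w$ based at $*$ defines a section $\gamma_w$, and we write $\sigma(w)=\sigma(\gamma_w)$.  Moving the end point $p(1)$ along $\eta$ shows that $\gamma_x$ is homotopic to $\gamma_{w_x}$.  Moving it along a loop shows that $\sigma$ is constant on twisted conjugacy classes.

Let $B(v,w)=\lk(v\times\{1/4\},w\times\{3/4\})$ be the Seifert form.  It is bilinear in the homology classes, and $B(v,w)-B(w,v)=\epsilon\langle v,w\rangle$ for a fixed sign $\epsilon$.  We claim that
\begin{equation}\label{cocycle}
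\sigma(vw)=\sigma(v)+\sigma(w)+2B(v,w).
\end{equation}
Represent $\gamma_v$ by a section which differs from $m$ only for $s\in[1/8,3/8]$, and $\gamma_w$ by one which differs from $m$ only for $s\in[5/8,7/8]$.  As cycles,
\[
\gamma_v=m+\hat v,\qquad\gamma_w=m+\hat w,\qquad\gamma_{vw}=m+\hat v+\hat w,
\]
where $\hat v$ and $\hat w$ lie in these two slabs and are homologous there to $v$ and $w$.  The same holds for the push-offs.  By general position, each of the sections is disjoint from each of the push-offs.  Bilinearity of the linking number now gives
\[
\sigma(vw)+\sigma(m)-\sigma(v)-\sigma(w)=\lk(\hat v,\hat w^\tau)+\lk(\hat w,\hat v^\tau)=2B(v,w).
\]
As $\sigma(m)=0$, this is (\ref{cocycle}).

By (\ref{cocycle}), $\sigma(vw)=\sigma(v)+\sigma(w)$ whenever $v$ is null-homologous.  So $\sigma$ is a homomorphism on $[\pi,\pi]$, and from $vw=[v,w]wv$ we get
\[
\sigma([v,w])=\sigma(vw)-\sigma(wv)=2\epsilon\langle v,w\rangle .
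\]
Hence $\sigma=2\epsilon\lambda$ on $[\pi,\pi]$.  Both sides are constant on twisted conjugacy classes, and every such class meets $[\pi,\pi]$.
\end{proof}

\subsection{The Formula}

Let $x_1,\dots,x_{2g}$ be a basis of $\pi$.  The Fox derivatives $\partial_{x_i}:\pi\to\Z[\pi]$ are defined by $\partial_{x_i}x_{i'}=\delta_{ii'}$ and $\partial(vw)=\partial v+v\,\partial w$.  We use the formula for the Reidemeister trace (\cite{FH}, see \cite{Ji} for background): in the free abelian group on the twisted conjugacy classes of $\pi$,
\begin{equation}\label{trace}
\sum_{x\in\mathrm{Fix}}\ind(x)\,w_x\;=\;1-\sum_i\partial_{x_i}\varphi(x_i).
\end{equation}
To check the conventions, recall that the left side is a homotopy invariant and can be computed on a wedge of circles.  There the vertex contributes $1$.  An occurrence of $x_i$ in the word $\varphi(x_i)$, preceded by the word $v$, contributes $-v$, and an occurrence of $x_i^{-1}$ contributes $vx_i^{-1}$.  The fixed annulus $\{u\le1\}$ does not contribute, since it is removed by making $\psi$ slightly positive there.

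\begin{definition}
Let $R_K(q)\in\Z[q,q^{-1}]$ be the image of the right side of (\ref{trace}) under the linear map which sends $w\in\pi$ to $q^{\lambda(w)}$.
\end{definition}

\begin{theorem}\label{formula}
Let $K$ be a fibered knot of genus $g\ge1$, and let $\ell$ divide $r=n-1+2g$.  Then $Ru_\ell(E(n)_K)-c_\ell(n,g)$ is the sum of the coefficients of $q^i$ in $R_K(q)$, taken over those $i$ for which $2i$ has order $\ell$ in $\Z/r$.
\end{theorem}

\begin{proof}
Choose $J$ as in Lemma \ref{outside}.  It is admissible by Lemmas \ref{confine}, \ref{outside} and \ref{sign}, so by Theorem \ref{inv} it computes the invariant.  The tori in $W'$ contribute $c_\ell(n,g)$.  The remaining tori are the $T_x$.  By Lemmas \ref{sign}, \ref{selflink} and \ref{twolambda}, the sign of $T_x$ is $\ind(x)$ and its order is that of $2\lambda(w_x)$ in $\Z/r$.  Now apply (\ref{trace}).
\end{proof}

{\bf Remark:} The value $R_K(1)$ is the Lefschetz number of $\varphi$, which is determined by $\Delta_K$.  This is the part of $R_K$ seen by the unrefined invariant.

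\section{\label{calc}Some Calculations}

In this section we construct the knots $K_j$ and prove Theorem \ref{main}.

\subsection{The Knots $K_j$}

Let $\Sigma$ have genus $3$.  Choose a basis $a,b,c,d,f,h$ of $\pi$ for which the boundary is $[a,b][c,d][f,h]$ and $\langle a,b\rangle=\langle c,d\rangle=\langle f,h\rangle=1$.  Put
\[
y=bab^{-1},\qquad e=y^{-1}c,\qquad p=[c,d]f,\qquad P=[c,d]fh^{-1}.
\]
Consider the following endomorphisms of $\pi$, where generators which are not listed are fixed:
\begin{align*}
\alpha&:\quad a\mapsto ab^{-1},\quad b\mapsto y,\quad c\mapsto cd,\quad d\mapsto c^{-1},\\
\beta_1&:\quad c\mapsto p^{-1}cp,\quad d\mapsto p^{-1}dp,\quad f\mapsto p^{-1}fp,\quad h\mapsto hp,\\
\beta_2&:\quad f\mapsto fh^{-1},\\
\delta&:\quad b\mapsto e^{-1}b,\quad c\mapsto e^{-1}ce,\quad d\mapsto de.
\end{align*}
The maps $\alpha$ and $\beta_2$ are clearly invertible.  The map $\beta_1$ fixes $p$, and $\delta$ fixes $e$, so their inverses are obtained by replacing $p$ and $e$ by $p^{-1}$ and $e^{-1}$.  All four maps fix the boundary word.  For $\beta_1$ and $\delta$ this is seen from
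\[
[c,d][f,h]=p\cdot hf^{-1}h^{-1},\qquad [a,b][c,d]=a\cdot e\cdot dc^{-1}d^{-1}.
\]
By the Dehn-Nielsen theorem they are induced by diffeomorphisms of $\Sigma$ which are the identity near the boundary.  Define
\[
\varphi_j=\beta_2\,\beta_1\,\alpha\,\delta^j,\qquad j\ge0 .
\]
We have $\alpha(y)=yb^{-1}$, and therefore
\[
Q:=\varphi_j(e)=by^{-1}P^{-1}cdP
\]
does not depend on $j$.  Explicitly, $\varphi_j$ is given by
\begin{equation}\label{phij}
\begin{aligned}
a&\mapsto ab^{-1},& b&\mapsto Q^{-j}y,\\
c&\mapsto Q^{-j}P^{-1}cdP\,Q^j,\qquad& d&\mapsto P^{-1}c^{-1}P\,Q^j,\\
f&\mapsto P^{-1}fh^{-1}P,& h&\mapsto hP .
\end{aligned}
\end{equation}

\begin{lemma}\label{knots}
The map $\varphi_j$ is the monodromy of a fibered knot $K_j\subset S^3$ with Alexander polynomial $(t^2-t+1)^3$.
\end{lemma}

\begin{proof}
The fundamental group of the open book with monodromy $\varphi_j$ is the quotient of $\pi$ by the relations $x=\varphi_j(x)$.  The relations for $a$ and $h$ give $b=1$ and $P=1$.  The relation for $f$ then gives $h=1$.  Now $y=a$ and $Q=a^{-1}cd$.  The relations for $b$ and $d$ read $a=Q^j$ and $cd=Q^j$.  Hence $Q=1$ and $a=cd=1$.  The relation for $c$ gives $c=cd=1$, so $d=1$.  Finally $P=1$ gives $f=1$.  The group is trivial, so the open book is $S^3$ by the Poincar\'e conjecture \cite{MoT}.

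The Alexander polynomial is the characteristic polynomial of $\varphi_j$ on homology.  There $e=c-a$ and $Q=b-a+c+d$, and (\ref{phij}) gives $\varphi_j(e)=Q$ and $\varphi_j(Q)=Q-e$.  So the span of $e$ and $Q$ is invariant.  The action on this span and the action on the quotient are both independent of $j$.  For $j=0$ the matrix has three $2\times2$ diagonal blocks, each with trace $1$ and determinant $1$.
\end{proof}

{\bf Remark:} The map $\alpha$ is the monodromy of the square knot, and $\delta$ is the Dehn twist along $e$, used in the manner of Stallings \cite{St}.  The factor $\beta_2\beta_1$ adds two Hopf bands, the first of which crosses $e$ twice.  This description motivated the example but is not used below.

\subsection{The Polynomial $R_{K_j}$}

Let $\Gamma_j=Q^{-1}+\dots+Q^{-j}\in\Z[\pi]$.  We say that a sequence in $\Z[\pi]$ is {\it bounded} if the sum of the absolute values of the coefficients is bounded independently of $j$.

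\begin{lemma}\label{fox}
Up to twisted conjugacy for $\varphi_j$, and up to a bounded sequence,
\[
\sum_x\partial_x\varphi_j(x)=\Gamma_j\,\big(QP^{-1}c+by^{-1}-b-1\big).
\]
\end{lemma}

\begin{proof}
For each Fox derivative we have $\partial(Q^{-j})=-\Gamma_j\,\partial Q$ and $\partial(Q^j)=Q^j\Gamma_j\,\partial Q$.  All terms which do not come from differentiating $Q^{\pm j}$ in (\ref{phij}) form a bounded sequence.  The remaining terms are
\[
-\Gamma_j\,\partial_bQ-\Gamma_j\,\partial_cQ+\varphi_j(c)\,\Gamma_j\,\partial_cQ+\varphi_j(d)\,\Gamma_j\,\partial_dQ .
\]
Since $\varphi_j(z)w\sim wz$, this is equivalent to $\Gamma_j\,\mathcal D(Q)$, where
\[
\mathcal D(w)=-\partial_bw+(\partial_cw)(c-1)+(\partial_dw)\,d .
\]
The map $\mathcal D$ satisfies $\mathcal D(vw)=\mathcal D(v)+v\mathcal D(w)$.  It vanishes on $a,f,h$, and $\mathcal D(b)=-1$, $\mathcal D(c)=c-1$, $\mathcal D(d)=d$.  From this we find
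\[
\mathcal D(y^{-1})=y^{-1}-1,\qquad\mathcal D(cd)=c-1+cd,\qquad\mathcal D(P)=\mathcal D([c,d])=c-1 .
\]
Therefore
\begin{align*}
\mathcal D(Q)&=-1+b(y^{-1}-1)+by^{-1}P^{-1}\big(-(c-1)+(c-1+cd)+cd(c-1)\big)\\
&=-1-b+by^{-1}+by^{-1}P^{-1}cd\,c .
\end{align*}
The last term is $QP^{-1}c$.
\end{proof}

\begin{lemma}\label{values}
For the monodromy $\varphi_j$ and every integer $i$,
\[
\lambda(Q^i)=i,\qquad\lambda(Q^ib)=i,\qquad\lambda(Q^iP^{-1}c)=0 .
\]
\end{lemma}

\begin{proof}
We compute in $\mathcal H$ and write $\varphi=\varphi_j$.  Generators from different handles commute.  In particular $f$, $h$ and $P$ commute with $a,b,c,d$, and $Q=by^{-1}cd$.  We have $\langle Q,a\rangle=\langle Q,c\rangle=-1$ and $\langle Q,d\rangle=1$, so $Q$ commutes with $cd$ and with $yc^{-1}$.  Now (\ref{phij}) gives
\[
\varphi(bd)=yc^{-1},\qquad\varphi(cd)=cdc^{-1}Q^j .
\]
For any $w$ we obtain, using $yby^{-1}=\mathbf zb$,
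\[
\varphi(bd)\,Qw\,(bd)^{-1}=yby^{-1}d\,w\,(bd)^{-1}=\mathbf z\,(bd)\,w\,(bd)^{-1}=\mathbf z^{1+\langle bd,w\rangle}w .
\]
Since $\langle bd,Q\rangle=0$, it follows that
\begin{equation}\label{slope}
\lambda(Q^iw)=\lambda(w)+i\big(1+\langle bd,w\rangle\big).
\end{equation}

Taking $w=1$ proves the first formula.  Next, $\varphi(a)\,b\,a^{-1}=1$, so $\lambda(b)=0$.  As $\langle bd,b\rangle=0$, the second formula follows.

For the third, note that $\langle bd,P^{-1}c\rangle=\langle bd,c\rangle=-1$.  By (\ref{slope}), neither $\lambda(Q^iP^{-1}c)$ nor $\lambda(Q^ic)$ depends on $i$.  Finally,
\[
\varphi(h)\,P^{-1}c\,h^{-1}=c,\qquad\varphi(cd)\,Q^{-j}c\,(cd)^{-1}=1 ,
\]
so $\lambda(P^{-1}c)=\lambda(c)=\lambda(Q^{-j}c)=0$.
\end{proof}

\begin{prop}\label{poly}
Let $K'$ be a fibered knot or the unknot.  Then
\[
R_{K_j\#K'}(q)=-j+2\sum_{i=1}^jq^{-i}-U_j(q)+V_j(q),
\]
where $U_j$ has non-negative coefficients, and the sum of the absolute values of the coefficients of $V_j$ is bounded independently of $j$.
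\end{prop}

\begin{proof}
The fiber surface of $K_j\#K'$ is a boundary connected sum, and the monodromy acts on the free product of the two fundamental groups factor by factor.  So $K'$ adds to (\ref{trace}) only terms which do not depend on $j$.  The twisted conjugacies in Lemmas \ref{fox} and \ref{values} remain valid.

By (\ref{trace}) and Lemma \ref{fox}, up to a bounded error $V_j$ the polynomial is the image of
\[
\sum_{i=1}^j\big(-Q^{1-i}P^{-1}c+Q^{-i}b+Q^{-i}-Q^{-i}by^{-1}\big).
\]
Lemma \ref{values} evaluates the first three terms.  The fourth gives $-U_j$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The knots $K_j\#K'$ all have the same genus $g\ge3$, and by Lemma \ref{knots} they have the same Alexander polynomial.  The first assertion thus follows from Section \ref{surgery}.

By (\ref{r}) we have $r\ge6$.  Hence $r'=r/\gcd(r,2)$ is at least $3$.  The element $2i$ has order $1$ in $\Z/r$ exactly when $r'$ divides $i$.  By Theorem \ref{formula} and Proposition \ref{poly}, there is a constant $C$, independent of $j$, such that
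\[
Ru_1(X_j)\le C-j+2\Big\lfloor\frac{j}{r'}\Big\rfloor\le C-\frac j3 .
\]
So $Ru_1(X_j)\to-\infty$.  By Theorem \ref{inv}, only finitely many of the $X_j$ lie in any one deformation class.\qed

\subsection{Smooth Structures}

The refined invariants are defined through embedded symplectic tori, and our arguments give no reason for them to be diffeomorphism invariants.  Either answer has a consequence.

\begin{cor}
At least one of the following holds.
\begin{enumerate}
\item There are infinitely many pairwise non-diffeomorphic symplectic manifolds $E(2)_K$ with the same Seiberg-Witten invariants.
\item Some smooth manifold homeomorphic to the K3 surface carries infinitely many symplectic forms which have the same first Chern class and are pairwise not deformation equivalent.
\end{enumerate}
\end{cor}

\begin{proof}
Take $n=2$ in Theorem \ref{main}, and pass to a subsequence on which $Ru_1(X_j)$ is injective.  If the first statement fails, infinitely many of these $X_j$ are diffeomorphic to one manifold.  Transport their symplectic forms to it.  They all induce the same orientation, because the signature is non-zero.  By \cite{T2} their first Chern classes are Seiberg-Witten basic classes, of which there are finitely many.  So infinitely many of the forms have the same first Chern class.
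\end{proof}

\begin{question}
Is $Ru_\ell(E(n)_K)$ determined by the smooth manifold $E(n)_K$?
\end{question}

\end{document}
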